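# Bogoliubov propagator and two-body contact of a doped Mott insulator beyond the random-phase approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** The one-particle spectral function of a Bose gas contains both its excitation spectrum and its momentum distribution. We determine it rigorously for the three-dimensional Bose-Hubbard model next to any Mott lobe, at fixed and sufficiently large $U/t$, in the thermodynamic limit and with no cutoff on occupation numbers. At momenta of the order of the inverse healing length $k_*$, it converges at small doping to the Bogoliubov form multiplied by the quasi-particle weight $Z$, with the exact effective mass and scattering length. The anomalous branch therefore has weight $Zn_k^{\rm Bog}$, with tail $Z\mathcal C/k^4$, where $\mathcal C$ is the contact defined by the pressure. We prove the same tail for the equal-time momentum distribution in a window above $k_*$.

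## Introduction

In a dilute Bose gas, Tan's contact fixes both the dependence of the pressure on the scattering length and the $1/k^4$ tail of the momentum distribution [1]. Near the density-driven Mott transition the bosons are dense, but the doped quasi-particles are dilute [2,3]. Bhateja, Dupuis and Rançon [4,5] have argued that Tan's relation survives there. In a strong-coupling random-phase approximation (RPA), they find a gapless negative-energy branch of weight $Zn_k^{\rm Bog}$, and the tail is its large-$k$ limit. This approximation is uncontrolled. It misses the exact scattering length even at the edge of the empty lobe [5].

Existing rigorous results concern other regimes. Convergent expansions control gapped ground states and their quasi-particles [6–8], but not a finite density of them. The leading term of the Bose-Hubbard energy is known near zero filling [9]. For continuum gases, Bogoliubov's spectrum is known in boxes of the size of the healing length [10], and a recent preprint obtains the equal-time distribution of hard spheres in infinite volume [11]. We know of no proof of the form of the propagator in a doped Mott insulator.

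In this Letter we give one. The main obstacle is that energy estimates make the condensate locally uniform only with high probability, and the rare exceptions could outweigh the quantum fluctuations. We therefore measure nonlinear terms by a double commutator, which is insensitive to static defects.

## Model and result

We study

$$H=-t\sum_{\langle xy\rangle}(\psi_x^\dagger\psi_y+\text{h.c.})+\frac U2\sum_xn_x(n_x-1)$$

in a periodic cube of volume $\mathcal V$, with $t=1$. Fix a filling $n_{\rm MI}\ge1$, and take $\alpha=+$ for particle doping or $\alpha=-$ for hole doping. The critical point $\mu_\alpha$ and the parameters $m^*,a^*,Z$ are defined below by the exact one- and two-quasi-particle problems. Put $\nu=\alpha(\mu-\mu_\alpha)$ and $\delta=\alpha(n-n_{\rm MI})$.

Let $\Psi$ be a ground state of $H-\mu N$ with definite $N$. By Perron–Frobenius it is real and translation invariant. With $\mathsf L=H-\mu N-E_0\ge0$, define

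$$A(k,\omega)=\langle\psi_k\,\delta(\omega-\mathsf L)\,\psi_k^\dagger\rangle-\langle\psi_k^\dagger\,\delta(\omega+\mathsf L)\,\psi_k\rangle,\qquad n_k^{\rm sing}=\langle\psi_k^\dagger\psi_k\rangle-n_k^{\rm MI}.$$

The Bogoliubov quantities are

$$\epsilon_k=\frac{k^2}{2m^*},\qquad \mathcal E_k=\sqrt{\epsilon_k(\epsilon_k+2\nu)},\qquad n_k^{\rm Bog}=v_k^2=u_k^2-1=\frac{\epsilon_k+\nu}{2\mathcal E_k}-\frac12,$$

$$A^{\rm Bog}(k,\omega)=\alpha\big[u_k^2\,\delta(\omega-\alpha\mathcal E_k)-v_k^2\,\delta(\omega+\alpha\mathcal E_k)\big],$$

and $k_*=2\sqrt{m^*\nu}$. A bar denotes the average $\overline F=\kappa^{-3}\int d^3k\,\phi(k/\kappa)^2F_k$. Here $\phi$ is any fixed real, even, smooth function supported in $1\le|p|\le2$, with $\int\phi^2=1$. It may be arbitrarily narrow.

**Theorem.** There is an absolute constant $\beta>0$ such that the following holds for $U\ge U_0(n_{\rm MI})$, when $\mathcal V\to\infty$ and then $\nu\to0^+$.

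(i) The pressure and the doping obey

$$P-P_{\rm MI}=\frac{m^*\nu^2}{8\pi a^*}[1+O(\nu^\beta)],\qquad \delta=\frac{m^*\nu}{4\pi a^*}[1+O(\nu^\beta)].$$

The contact density is thus $\mathcal C=(m^*\nu)^2\simeq(4\pi a^*\delta)^2$.

(ii) For $\nu^\beta\le\kappa/k_*\le\nu^{-\beta}$ and every $\chi\in C_c^\infty(\mathbb R)$,

$$\overline{\int d\omega\,\chi(\omega/\mathcal E_\kappa)\,\big[A-ZA^{\rm Bog}\big](k,\omega)}=O(\nu^{5\beta}).\tag{1}$$

(iii) In the same range, $\overline{n^{\rm sing}}\ge Z\,\overline{n^{\rm Bog}}-O(\nu^{5\beta})$. If also $\kappa/k_*\ge\nu^{-\beta/2}$, then

$$\overline{n^{\rm sing}}=Z\,\mathcal C\;\overline{k^{-4}}\,[1+o(1)].\tag{2}$$

Part (ii) is the main result. Its error is small compared with $v_k^2$, which is at least of order $\nu^{4\beta}$, so it resolves the anomalous branch over the whole range.

In the proof we fix absolute constants $1\gg\gamma\gg\zeta\gg\beta\gg\eta>0$, then an integer $m_0\gg1/\eta$, and finally $U_0$. The symbol $\lesssim$ allows a constant and a factor $\nu^{-C\eta}$. Constants $C$ in powers of $\nu$ are absolute. Kernels on $\mathbb Z^3$ are periodized, and errors that vanish as $\mathcal V\to\infty$ at fixed $\nu$ are omitted.

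## Mott insulator and MI-SF transition

Let $j_x=\alpha(n_x-n_{\rm MI})$. Call a site *neutral* if $j_x=0$, *light* if $j_x=1$, and *heavy* otherwise. Set $c_x=|0\rangle\langle1|_x$. Let $B_x=\psi_x$ for $\alpha=+$ and $B_x=\psi_x^\dagger$ for $\alpha=-$. Up to a constant and a multiple of $N$, the interaction is $H_0=\frac U2\sum j_x(j_x-1)$, which is nonzero only on heavy sites.

A *term* $T$ acts on a finite set of sites and shifts each $j_x$ by a fixed amount. Each of these sites has a prescribed type before and after, never neutral on both sides. The size $|T|$ is the smallest constant such that its matrix elements are at most $|T|\,\mathfrak m$, where

$$\mathfrak m=\max_x\{1,\min(|j_x|,|j_x'|)\}.$$

The *degree* of a side of $T$ is its number of light sites, capped at $m_0$. It is $m_0$ if that side has a heavy site.

**Lemma 1** (Appendix A). A real, number-conserving unitary that respects the lattice symmetries maps $H-\mu N$, up to a constant, to

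$$K=H_0+\sum_{x,y}[h(x-y)-\nu\delta_{xy}]\,c_x^\dagger c_y+\sum_{m=2}^{m_0}V_m,\tag{3}$$

where the terms of $V_m$ have degree $m$ on both sides. The norm $\sum_{T\ni0}|T|\,e^{|{\rm supp}\,T|+{\rm diam}\,T}$ of $K-H_0$ is bounded. In this norm, $h+Z_0\Delta$ and the terms of the $V_m$ without heavy sites are $O(1/U)$, where $Z_0=n_{\rm MI}+(1+\alpha)/2$. The operator $B_x$ changes by $O(1/U)$, with exponential decay away from $x$. All coefficients converge as $\mathcal V\to\infty$.

We work in the new frame, where the Mott state is the neutral configuration. The point $\mu_\alpha$ is defined by $\hat h(0)=0$. Then $\hat h(k)=k^2/2m^*+O(k^4)$ and $\hat h(k)\ge k^2/C$. Write $B=\mathsf z*c+B'$, where $\mathsf z*c$ is the part linear in $c$. The quasi-particle weight is $Z=\hat{\mathsf z}(0)^2$.

On two-particle wave functions, $K$ acts as $h_x+h_y+\Sigma-2\nu$. Here $\Sigma=V_2$ for $x\ne y$, while on $x=y$ the operator $\Sigma$ cancels $h_x+h_y$ and so enforces the hard core. The zero-energy solution is

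$$\varphi=1-G*S,\qquad S=\Sigma\varphi,\qquad G=(2h)^{-1}.$$

It exists by contraction, since $S(r)=O(1/U)$ for $r\neq0$ and $S(0)$ is fixed by $\varphi(0)=0$.

The kernel $G$ differs from the nearest-neighbor one, $G_0$, by $O(U^{-1}(1+|r|)^{-1})$. Hence $0\le\varphi\le1$, $1-\varphi\le C/(1+|r|)$ and $|\nabla\varphi|\le C/(1+|r|)^2$. We define

$$\frac{4\pi a^*}{m^*}=g=\sum_rS(r)=2\langle1-\varphi,h(1-\varphi)\rangle+\langle\varphi,V_2\varphi\rangle.\tag{4}$$

As $U\to\infty$, we have $Z\to Z_0$, $m^*\to1/2Z_0$ and $4\pi a^*\to1/w$, where $w=0.2527\ldots$ is Watson's constant [12].

## Low-energy states

Let $\nu\le\lambda^2\le\nu^{1/2}$. A *low-energy vector* $\Phi$ has norm at most one and lies in the spectral subspace $\mathsf L\le\lambda^2$.

**Lemma 2** (Appendix B). For low-energy $\Phi$ and $m\le m_0$,

$$\|c_{x_1}\cdots c_{x_m}\Phi\|\lesssim\lambda^m,\qquad\|j_x\mathbb 1_{x\text{ heavy}}\Phi\|\lesssim\lambda^{m_0}.$$

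Terms of degree $m_0$, including everything with a heavy site, are therefore smaller than any power of $\nu$ that we need. We drop them from now on, so that $[c_x,c_y^\dagger]=\delta_{xy}(1-2c_x^\dagger c_x)$.

Write $c(\theta)=\sum\theta(x)c_x$ and $\mu_m(y)=\sup\|c_{x_1}\cdots c_{x_m}y\|$. Call $y$ *dilute* if $\mu_m(y)\lesssim\lambda^m$ for all the orders $m\le C/\eta$ that occur. Call $c(\theta)$ and $c^\dagger(\theta)$ *smooth* if $\|\theta\|_1\lesssim1$ and $\|\theta\|_\infty\lesssim\lambda^2$. Commutation gives

$$\mu_m(c^\dagger(\theta)y)\le\|\theta\|_1\mu_{m+1}(y)+\|\theta\|_2\mu_m(y)+m\|\theta\|_\infty\mu_{m-1}(y).$$

So a product $W$ of $n$ smooth operators maps a dilute vector to $\lambda^n$ times a dilute vector. Hölder's inequality for $W^\dagger W$, with exponent $\lceil1/\eta\rceil$, then gives

$$y\text{ dilute},\quad\|y\|\lesssim\varepsilon,\quad\varepsilon\ge\nu\quad\Longrightarrow\quad\|Wy\|\lesssim\lambda^n\varepsilon.\tag{5}$$

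In the same way, $\sum_x|\theta(x)|\,\|c_xy\|^2\lesssim\lambda^2\varepsilon^2$. We also use

$$\Big\|\sum_zc_z^\dagger y_z\Big\|^2\le\sum_z\|y_z\|^2+\sum_{z\ne z'}\|c_{z'}y_z\|\,\|c_zy_{z'}\|.\tag{6}$$

The equation of motion is

$$[c_x,K]=((h-\nu)c)_x+J_x+J_x',\qquad J_x=\sum\mathcal J(x,z;y,y')\,c_z^\dagger c_yc_{y'},\tag{7}$$

where $J'_x$ has at least two creators and three annihilators. Both vertices are exponentially localized. The matrix element of (7) between two- and one-particle states shows that $\mathcal J$ acts as $\Sigma$. Thus $\sum_{y,y'}\mathcal J(x,z;y,y')\varphi(y-y')=S(x-z)$. By (6),

$$\|J(f)\Phi\|+\lambda^{-1}\|J'(f)\Phi\|\lesssim\lambda^2\|f\|_2+\lambda^3\|f\|_1.\tag{8}$$

Let $c^R=\theta_R*c$. Here $\hat\theta_R(k)$ is a smooth function of $R|k|$ with values in $[0,1]$, equal to $1$ for $R|k|\le1$ and to $0$ for $R|k|\ge2$. Put $e_r(x)=r^{-3}(1+|x|/r)^{-10}$ and $R_0=\lambda^{-2/3}$.

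**Lemma 3** (Appendix C). Let $\Phi$ be a low-energy vector and $R_0\le R\le\nu^{\beta/4}/\lambda$. Then

$$\|(c_x-c_x^R)\Phi\|\lesssim\lambda^2R^{1/2},\tag{9}$$

$$\big\|[c_xc_y-\varphi(x-y)(c_z^R)^2]\Phi\big\|\lesssim\lambda^3\big(R^{1/2}+|x-z|+|y-z|\big).\tag{10}$$

If $|f|\le e_r$ with $r\ge R_0$, then also

$$\Big\|J(f)\Phi-\sum_z(S*f)(z)\,c_z^\dagger(c_z^R)^2\Phi\Big\|\lesssim\lambda^4R^{1/2}.\tag{11}$$

## Superfluid phase and contact

Take $\Phi=\Psi$ and $\lambda^2=\nu$. Set $\rho=\nu/g$, $R=\nu^{-2/5}$, $b_*=c_0^R$ and $r=\nu^{-1/30}$.

For an upper bound on the energy we use a Jastrow state, in the spirit of Dyson [13]. Cut off $1-\varphi$ smoothly at distance $r$ to obtain $\varphi_r$. Give a set $I$ of light sites the amplitude $\rho^{|I|/2}\prod_{\{x,y\}\subset I}\varphi_r(x-y)$. On this state, $c_x$ acts as $\rho^{1/2}F_x$, where

$$F_x=\prod_y\big[1-(1-\varphi_r(x-y))c_y^\dagger c_y\big]\in[0,1].$$

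Any $m$ given sites are thus light with probability at most $\rho^m$. Expanding $F_x$ gives $\langle c_x^\dagger c_x\rangle=\rho+O(r^3\rho^2)$ and, up to $O(r^6\rho^3)$,

$$\langle(c_x-c_{x'})^\dagger(c_x-c_{x'})\rangle=\rho^2\sum_y[\varphi_r(x-y)-\varphi_r(x'-y)]^2,$$

$$\langle c_x^\dagger c_y^\dagger c_{x'}c_{y'}\rangle=\rho^2\varphi_r(x-y)\varphi_r(x'-y').$$

By (4), the energy per site is $-\nu^2/2g+O(\nu^2/r)$.

For the lower bound, decompose each hop into unit steps. This writes $h$ as a quadratic form in the lattice gradient, with matrix $Z_0+O(1/U)$. The square root of this matrix gives $h=\sum_{i=1}^3d_i^\dagger d_i$, with exponentially decaying kernels $d_i$ of zero sum. Since $0\le\hat\theta_R\le1$,

$$\|c(d_i)\Psi\|^2\ge\|c(\theta_R*d_i)\Psi\|^2+\|y_i\|^2,\qquad y_i=c(d_i-\theta_R*d_i)\Psi.$$

The number $M_r$ of light sites in the ball of radius $r$ satisfies $1\ge M_r-M_r(M_r-1)$. Hence

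$$\|y_i\|^2\ge\sum_{|z|\le r}\|c_zy_i\|^2-O(r^6\nu^{3-C\eta}).$$

By (10), $c_zy_i=(d_i\varphi)(z)\,b_*^2\Psi+O(\nu^{13/10-C\eta})$. We treat $V_2$ with (10) and the density with (9). The higher $V_m$ contribute $\lesssim\nu^3$. Using (4), we obtain

$$\frac{\langle K\rangle}{\mathcal V}\ge\frac1C\|\nabla b_*\Psi\|^2+\frac g2\|b_*^2\Psi\|^2-\nu\|b_*\Psi\|^2-C\nu^{2+1/32}.$$

Finally, $b_*^{\dagger2}b_*^2\ge(b_*^\dagger b_*)^2-CR^{-3}b_*^\dagger b_*$. Completing the square and comparing with the upper bound gives $\langle K\rangle/\mathcal V=-\nu^2/2g+O(\nu^{2+1/32})$ and

$$\|\nabla b_*\Psi\|^2+\|(b_*^\dagger b_*-\rho)\Psi\|^2\le C\nu^{2+1/32}.\tag{12}$$

Since $P-P_{\rm MI}=-\langle K\rangle/\mathcal V$ and $\delta=\|b_*\Psi\|^2+O(\nu^{5/4})$, this proves (i).

## Spectrum

We use the seminorm familiar from Bogoliubov's inequality,

$$\|O\|_E^2=\nu^{-1}\langle[O^\dagger,[K,O]]\rangle=\nu^{-1}\big(\|\mathsf L^{1/2}O\Psi\|^2+\|\mathsf L^{1/2}O^\dagger\Psi\|^2\big).$$

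Put $\ell=1/\kappa$, $b=c^{100\ell}$ and $\sigma=b^\dagger b-\rho$.

A *field of spread $s$*, with $s=\beta$ or $\gamma$, is $\nu^{-1/2}c(\theta)$ or its adjoint. Here $\theta$ is a smooth band-limited bump of bounded $\ell^1$ norm, whose width is of order between $\nu^{-1/2+s}$ and $\nu^{-1/2-s}$. A field is *small* if $\sum\theta=0$, and $\sigma_x/\nu$ also counts as a small factor. A *word* is a product of a bounded number of such fields and factors.

Each small factor has norm at most $\nu^{1/64-Cs}$ on $\Psi$. This follows from (12), translation invariance, (5), and $\|c^\dagger(\theta)y\|\le\|c(\theta)y\|+\|\theta\|_2\|y\|$.

**Lemma 4.** For words $W,W'$ of spread $s$, both $\|W\|_E^2$ and $|\langle[W,W'^\dagger]\rangle|$ are at most $\nu^{1/2-Cs}$. If $W$ has two small factors, both bounds gain a factor $\nu^{1/64}$.

*Proof.* For fields $X,X'$, the following sizes hold between dilute vectors.

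- $[X,X']$ is zero or $\pm\nu^{-1}\sum\theta\theta'(1-2c^\dagger c)$, which has size $\nu^{1/2-Cs}$.
- $\nu^{-1}[K,X]$ has size $\nu^{-Cs}$, by (7).
- $\nu^{-1}[X',[K,X]]$ has size $\nu^{1/2-Cs}$. Its constant part is zero or $\pm\nu^{-2}\langle\theta',(h-\nu)\theta\rangle$. The rest is a local sum, with weight $\nu^{-2}\theta\theta'$, of terms containing at least two operators.

Expand with the Leibniz rule. Each term of $[W^\dagger,[K,W]]$ contains either one double commutator, or one $[K,X]$ and one $[X',X'']$. Each term of $[W,W'^\dagger]$ contains one $[X,X']$. This gives the first claim.

These commutators involve at most three factors in the first expression, and one factor of $W$ in the second. So if $W$ has two small factors, a small factor is left untouched in every term.

Let the normal-ordered local vertex, if there is one, act on the bra and the ket through its annihilators. Vertices with more than two annihilators on one side are smaller by a factor $\nu$. On the side carrying the small factor, commute the annihilators to $\Psi$ and replace them by fields using (9) and (10). Then commute the small factor to $\Psi$ and apply (5). The commutations and replacements cause relative errors of at most $\nu^{1/4-Cs}$. ∎

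*Step 1: the Gross-Pitaevskii equation.* Set $M=\nu^{-\zeta}$, $\Pi=\mathbb 1(\mathsf L\le M\nu)$, $R_1=\nu^{-1/2+\gamma}$ and $\bar c=c^{R_1}$. Define

$$\{c_x\}=((h-\nu)c)_x+g\,\bar c_x^\dagger\bar c_x^2,\qquad\{c_x^\dagger\}=-\{c_x\}^\dagger,$$

and extend $\{\cdot\}$ to words by the Leibniz rule. For a word of spread $\beta$,

$$\|\Pi([W,K]-\{W\})\Pi\|\le\nu^{5/4+\gamma/3}.\tag{13}$$

Indeed, by (7) we must evaluate $\langle c_zW_1\Phi,\,c_yc_{y'}W_2\Phi'\rangle$, where $W_1,W_2$ are words and $\Phi,\Phi'$ are low-energy vectors with $\lambda^2=M\nu$. We replace $c_z$ by $\bar c_z$ and $c_yc_{y'}$ by $\varphi(y-y')\bar c_z^2$. To do so, commute the differences through the words, at relative cost $\nu^{1/2-C\zeta}$, and use (9), (10) and (5).

The relative error is at most $M^C\lambda R_1^{1/2}\le\nu^{1/4+\gamma/2-C\zeta}$. Replacing $S*\theta$ by $g\theta$ and dropping $J'$ cost only $\nu^{1-C\zeta}$. This proves (13).

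*Step 2: linearization.* Let $\hat f=(2\pi/\kappa)^{3/2}\phi(k/\kappa)$, so that $\|f\|_2=1$. We also allow $\hat f$ to be multiplied by $u,v$, powers of $\mathcal E/\nu$ and similar symbols, which changes bounds by $\nu^{-C\beta}$. We evaluate these symbols with $\hat h$ in place of $\epsilon_k$, a relative change of $O(\kappa^2)$. Define

$$O_1(f)=c(f),\qquad O_2(f)=\rho^{-1}\sum_xf(x)\,c_x^\dagger b_x^2.$$

A product of up to five factors $b,b^\dagger$ has Fourier support disjoint from that of $f$. So in both operators $c$ may be replaced by $c^{\ell/4}-b$, or by $q=\bar c-b$. Each $O_i$ is thus a sum of words of spread $\beta$, with total coefficient at most $\nu^{-1/4-C\beta}$.

Let $\mathcal N$ denote any sum of words of spread $\gamma$ with two small factors and total coefficient at most $\nu^{-1/4-C\gamma}$. Lemma 4 gives, for $O=O_i$ or another such sum,

$$\|O_i\|_E\le\nu^{-C\beta},\qquad\|\mathcal N\|_E\le\nu^\gamma,\qquad|\langle[\mathcal N,O^\dagger]\rangle|\le\nu^\gamma.\tag{14}$$

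Its proof also gives, with $i,j\in\{1,2\}$,

$$\langle[O_i(f),O_j(f')^\dagger]\rangle=(-1)^{i+1}\delta_{ij}\langle f,f'\rangle+O(\nu^\gamma).\tag{15}$$

This is because only the commutator of $q$ with $q^\dagger$ leaves no small factor, and $b_x^2b_{x'}^{\dagger2}$ equals $\rho^2$ up to small factors and commutators.

Insert $\bar c=b+q$ in $\{c\}$ and use $g\rho=\nu$. After smearing,

$$\{c\}=(hb+g\sigma b)+(h+\nu)q+g\,q^\dagger b^2+g\,(2\sigma q+b^\dagger q^2+2q^\dagger bq+q^\dagger q^2).$$

Every term has a small factor, and those in the last bracket have two. The first bracket drops out against $f$ and against $fb^2$, by Fourier support. Therefore

$$\{O_1(f)\}=O_1((h+\nu)f)+\nu O_2(f)+\nu\mathcal N,$$

$$\{O_2(f)\}=-O_2((h+\nu)f)-\nu O_1(f)+\nu\mathcal N.\tag{16}$$

Three observations give the second line.

- The terms containing $\{b\}$ also contain $q^\dagger$, so they have two small factors.
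- Moving $h$ from $q^\dagger$ to $f$ produces only terms with both $q^\dagger$ and a difference of $b$'s.
- We have $b^{\dagger2}b^2=(\rho+\sigma)^2-b^\dagger[b,b^\dagger]b$. The last term has been omitted from (16). It contributes at most $\nu^{5/4-C\zeta}$ between projectors $\Pi$.

The modes $\Gamma_+(f)=O_1(uf)+O_2(vf)$ and $\Gamma_-(f)=O_1(vf)+O_2(uf)$ diagonalize (16). With (13), we get

$$\big\|\Pi\big(\nu^{-1}[\Gamma_\pm(f),K]-\mathcal D_\pm\big)\Pi\big\|\le\nu^{\gamma/4},\qquad\mathcal D_\pm=\pm\Gamma_\pm(\mathcal Ef/\nu)+\mathcal N.\tag{17}$$

*Step 3: poles and residues.* All these operators are real. Put $\mathbf v(O)=O\Psi\oplus O^\dagger\Psi$, $\mathcal L=(-\mathsf L\oplus\mathsf L)/\nu$ and $\mathsf s=(-1)\oplus1$. Then

$$\mathbf v([O,K])=\nu\mathcal L\,\mathbf v(O),\qquad\|O\|_E=\big\||\mathcal L|^{1/2}\mathbf v(O)\big\|,\qquad\langle[O,O^\dagger]\rangle=\langle\mathbf v(O),\mathsf s\,\mathbf v(O)\rangle.$$

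Let $\mathsf e$ be $\mathcal E_k/\nu$ evaluated at the total momentum. It commutes with $\mathcal L$, and it lies between $\nu^{C\beta}$ and $\nu^{-C\beta}$ on our vectors. Let $\mathbf w_\pm=\mathbf v(\Gamma_\pm(f))$. Translation covariance gives $\mathbf v(\mathcal D_\pm)=\pm\mathsf e\,\mathbf w_\pm+\mathbf v(\mathcal N)$.

Let $\Pi_0,\Pi_1,\Pi_2$ project on $|\mathcal L|<1/M$, on $1/M\le|\mathcal L|\le M$, and on $|\mathcal L|>M$. Equations (14) and (17) give

$$\|(\mathcal L\mp\mathsf e)\Pi_1\mathbf w_\pm\|+\|\Pi_1\mathbf v(\mathcal N)\|\le\nu^{\gamma/5},\tag{18}$$

$$\|\Pi_0\mathbf v(\mathcal D_\pm)\|+\|\Pi_2\mathbf v(\mathcal D_\pm)\|\le M^{-1/2}\nu^{-C\beta}.\tag{19}$$

For the first term in (19), we used (17) to replace $\mathbf v(\mathcal D_\pm)$ by $\mathcal L\mathbf w_\pm$.

Equation (18) locates the poles. To find the residues, compute $\langle[\mathcal D_\pm,\mathcal D_\pm^\dagger]\rangle$ in two ways.

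- By (14) and (15), it is $\pm\|\mathcal Ef/\nu\|_2^2+O(\nu^{\gamma/2})$.
- By (18) and (19), it is $\pm\|\mathsf e\,\Pi_1\mathbf w_\pm\|^2+O(\nu^{\zeta/2})$.

Replacing $f$ by $\nu f/\mathcal E$, we obtain

$$\|\Pi_1\mathbf w_\pm\|^2=\|f\|_2^2+O(\nu^{\zeta/2}).\tag{20}$$

The corresponding bilinear identity follows by polarization. Since $c(f)=\Gamma_+(uf)-\Gamma_-(vf)$, the $\Pi_1$ part of the spectral function of $c$ has weight $u^2$ at $\mathcal E$ and weight $-v^2$ at $-\mathcal E$.

It remains to treat frequencies near zero, where $\chi$ need not vanish. The total signed weight is $\langle[c(f),c^\dagger(f)]\rangle=1+O(\nu^{1/2})$. The $\Pi_1$ part accounts for $u^2-v^2=1$, and the $\Pi_2$ part is small by (14). So the signed weight in $\Pi_0$ is $O(\nu^{\zeta/3})$.

Applying $|\mathcal L|^{1/2}\Pi_0$ to the vector form of (17) gives $\||\mathcal L|^{1/2}\Pi_0\mathbf w_\pm\|\le\nu^{\zeta/2}$. This bounds the contribution of $\chi-\chi(0)$ to the $\Pi_0$ part. Hence (1) holds for the operator $c$, with $Z=1$ and $\alpha=+$.

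Finally, each term of $B'$ has a heavy site or at least three operators. With $\lambda^2=M\nu$, Lemma 2 gives $\|\Pi B'(f)\Pi\|\lesssim\lambda^3\|f\|_1$ and $\|\Pi c(f)\Pi\|\lesssim\lambda\|f\|_1$. Since $\lambda^4\|f\|_1^2\le\nu^{1/3}$, passing from $c$ to $B$ only multiplies the result by $Z$. For holes, $B=\psi^\dagger$ reverses the signs of $A$ and $\omega$. This proves (ii).

## Momentum distribution

For either sign of $\alpha$, $\overline{n^{\rm sing}}$ is $\langle B(f)^\dagger B(f)\rangle$ minus its Mott value. Expand this product, and keep the part $\|c(\mathsf z*f)\Psi\|^2$. The other pairs of terms are of two kinds.

- Pairs with disjoint supports have a heavy site or at least four operators. They contribute $\lesssim\nu^2\|f\|_1^2$.
- Overlapping pairs have total coefficient $O(\|f\|_2^2)$. They give the Mott value plus a remainder $\lesssim\nu$.

Thus

$$\overline{n^{\rm sing}}=Z\,[1+O(\kappa^2)]\,\|c(f)\Psi\|^2+O(\nu^{1/3}).\tag{21}$$

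The $\Pi_1$ part of $c(f)\Psi$ gives the lower bound in (iii).

Now suppose $\kappa/k_*\ge\nu^{-\beta/2}$. Lemma 3 then applies with $R=100\ell$ and $\lambda^2=\nu$. Equations (7), (8) and (11) give

$$\mathsf L\,c(f)\Psi+c((h-\nu)f)\Psi=-\nu\,O_2(f)\Psi+o(\nu).\tag{22}$$

Normal ordering gives

$$\rho^2\|O_2(f)\Psi\|^2\le\|b_0^2\Psi\|^2+\sum_{z,z'}f(z)f(z')\langle c_{z'}b_z^2\Psi,\,c_zb_{z'}^2\Psi\rangle.$$

By Fourier support, both operators $c$ in the sum may be replaced by $c-b$. By (9) and (5), the sum is then $\lesssim\ell^3\nu^4\ell=\nu^2(\nu\ell^2)^2$, which is $o(\nu^2)$. With (12), we conclude that $\|O_2(f)\Psi\|^2\le1+o(1)$.

On the other hand, $O_2(f)=\Gamma_-(uf)-\Gamma_+(vf)$ and $u=1+o(1)$. By (18) and (20), the vector $O_2(f)\Psi$ has weight $1+o(1)$ at $\mathsf L=\mathcal E_k\simeq\epsilon_k$. This exhausts its norm.

Solving (22), where $\mathsf L+\hat h-\nu\ge\kappa^2/C$, gives

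$$\|c(f)\Psi\|^2=\overline{(\nu/2\epsilon_k)^2}\,[1+o(1)].$$

Since $(\nu/2\epsilon_k)^2=\mathcal C/k^4$, Eq. (21) gives (2). ∎

## Conclusion

The gapless branches found in Refs. [4,5] are exact in the critical limit, provided $m^*$, $a^*$ and $Z$ take their exact few-body values. The range of (1) extends from the phonon regime, with velocity $\sqrt{4\pi a^*\delta}/m^*$, to the regime where the anomalous weight is $Z\mathcal C/k^4$. The proof does not assume Bose-Einstein condensation.

The result has three limitations.

1. It requires large $U/t$, and we have not evaluated $U_0$ or $\beta$.
2. For $k\sim k_*$ we obtain only a lower bound on the equal-time distribution. We have not excluded extra weight at frequencies $o(\nu)$ that cancels in $A$.
3. We make no claim at lattice-scale momenta, where the terms of order $\delta$ discarded in (21) can exceed the tail.

## Appendix A: Proof of Lemma 1

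We use a flow equation of the type introduced in Ref. [14]. Convergent dressings of gapped ground states were constructed in Refs. [7,8].

Let $V$ be the hopping operator. Let $\mathcal P$ select the terms with degree below $m_0$ on one side and a heavy site on the other. Such a term is a single matrix element on its support, and $[H_0,T]=\pm E_TT$ with $E_T\ge U$. Number conservation and the inequality $j(j-1)\ge|j|$ on heavy sites give

$$\sum_{x\in{\rm supp}\,T}\max(1,|j_x|,|j'_x|)\le CE_T/U.$$

The anti-Hermitian operator $\mathcal G=\sum_{T\in\mathcal PV}\pm T/E_T$ generates the unitary flow $\dot V=-\mathcal PV+[\mathcal G,V]$. Define

$$\|V\|_s=\mathcal V^{-1}\sum_T|T|\,e^{s|{\rm supp}\,T|+{\rm diam}\,T}.$$

In a product of two overlapping terms, a site that ends up neutral on both sides is re-expanded as the identity minus the light and heavy projectors. This site was counted twice, and $1+2e^s\le e^{2s}$ for $s\ge1$. The factor $\mathfrak m$ grows by at most the largest $|j|$ of the term of $\mathcal G$ on the overlap. Summing over relative positions therefore gives

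$$\|[\mathcal G,V]\|_s\le C_0U^{-1}\|\mathcal PV\|_s\,\partial_s\|V\|_s.$$

Let $s$ start at $2$ and obey $\dot s=-C_0\|\mathcal PV\|_s/U$. Then the derivative of $\|V\|_s$ along the flow is at most $-\|\mathcal PV\|_s$. So $\|V\|_s$ and the time integral of $\|\mathcal PV\|_s$ are bounded, and $s\ge3/2$ for large $U$.

To justify this argument, expand the flow in powers of the hopping. Each order is a finite sum of terms per site and solves a linear equation. The estimate applies to the sum of the norms of any finite number of orders, which proves convergence. Each fixed order is independent of the volume once the box is large.

The flow thus has a limit, with $\mathcal PV=0$. This limit differs from the initial $(1-\mathcal P)V$ by $O(1/U)$ in the norm $\|\cdot\|_{5/4}$. Number conservation makes the degrees on the two sides of each term equal. The only initial terms without heavy sites are the hops $-Z_0c_x^\dagger c_y$.

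The chemical potential adds a multiple of $\sum j_x$, whose heavy part we include in $V_{m_0}$. The same commutator estimate applies to $B_x$, with $x$ included in the diameter. ∎

## Appendix B: Proof of Lemma 2

We derive a differential inequality for few-body densities, an idea used for ferromagnets in Ref. [15]. Expectations are taken in the vector

$$\hat\Phi=\bigoplus_{n\ge0}2^{-(n+1)/2}(\mathsf L/\lambda^2)^n\Phi.$$

Let $a$ be a product of operators $|0\rangle\langle j|_x$, with $j\ne0$, over a set $I$ of sites. Let $K_I$ collect the terms of $K$ that meet $I$. No term is neutral on both sides of a site, so $a^\dagger K_Ia=0$. The inequality $\langle a^\dagger\mathsf La\rangle\ge0$ then gives

$${\rm Re}\,\langle a^\dagger a\,K_I\rangle\le2\lambda^2\langle a^\dagger a\rangle.\tag{B1}$$

For $\mathbf x=(x_1,\dots,x_m)$, define

$$\Phi(\mathbf x)=c_{x_1}\cdots c_{x_m}\hat\Phi,\qquad p=\|\Phi(\mathbf x)\|^2,\qquad D=\|\nabla\Phi(\mathbf x)\|^2.$$

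Let $Q(\mathbf x)$ project on the configurations in which every $x_i$ is non-neutral and every repeated site is heavy. Let $Y(\mathbf x)$ be the expectation of $Q(\mathbf x)\sum j(j-1)/2$, where the sum runs over the distinct sites of $\mathbf x$. Put $\mathcal K(\mathbf x)=e^{-|\mathbf x|_1/2m_0}$.

*Interaction terms.* Consider a term $T$ of degree at least two that meets $\mathbf x$. Let $\mathbf x^c$ denote the points outside its support. For a nonzero contribution to (B1), the number of points inside is at most the degree. By Cauchy–Schwarz, the contribution is at most $|T|$ times two norms, one for each side of $T$. Each is the norm of $\hat\Phi$ projected on that side's pattern and on $Q(\mathbf x^c)$, with the weight $\mathfrak m$ on the incoming side.

If the side has heavy sites, move all the inside points to one of them. The squared norm is at most four times the sum of the resulting values of $Y$.

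Otherwise, place the inside points on distinct light sites, which gives a tuple $\mathbf x'$. The part in which $\mathbf x^c$ contains a heavy site is bounded by $Y(\mathbf x')$. For the rest, choose an inside point $x'_i$ and another light site $y$ of that side. Since $c_y^2=0$, this part has norm at most

$$\|\Phi(\mathbf x')-\Phi(\mathbf x'|_{x'_i\to y})\|,$$

which is bounded by a sum of gradients along a path.

So a side with a heavy site is bounded by $(\mathcal K*Y)^{1/2}$, and any other side by $(\mathcal K*(Y+D))^{1/2}$. The prefactors are summable by Lemma 1.

*Two inequalities.* First sum (B1) over the configurations in $Q(\mathbf x)$ that have a heavy site among the $x_i$. The term $H_0$ gives $UY$. Hopping terms only move a light point, so they are bounded by nearby values of $Y$. Hence

$$Y\le CU^{-2}\,\mathcal K*(Y+D).$$

Next apply (B1) with all the points light. Write $h$ for $\sum_ih_{x_i}$. The hopping gives

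$${\rm Re}\langle\Phi,h\Phi\rangle=\tfrac12hp-\tfrac12\sum_{i,r\ne0}h(r)\,\|\Phi(\mathbf x+r_i)-\Phi(\mathbf x)\|^2.$$

All corrections without heavy sites are $O(1/U)$, so

$$hp+Z_0D\le(2m\nu+4\lambda^2)\,p+C\,\mathcal K*(D/U+UY).$$

For any weight $\Omega>0$ with $\mathcal K*\Omega\le C\Omega$, the two inequalities combine, at large $U$, into

$$\sum(h\Omega)\,p+\frac1C\sum\Omega\,(D+Y)\le(2m\nu+4\lambda^2)\sum\Omega\,p.\tag{B2}$$

For the ground state one may set $\lambda=0$. With $m=1$ and $\Omega=1$, Eq. (B2) shows that the Mott state is the ground state for small $\nu<0$. So $\mu_\alpha$ is indeed the lobe boundary.

*Averaged bound.* Let $\Lambda$ be a cube containing $N_\Lambda$ light sites. In three dimensions, a function on $\Lambda$ that vanishes at one point obeys $\sum|f|^2\le C|\Lambda|\sum|\nabla f|^2$, by the Sobolev inequality. Apply this to $x\mapsto c_xc_y\Phi'$ at fixed $N_\Lambda$, and sum over $y$. The result is

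$$\sum_{\langle xx'\rangle\subset\Lambda}(c_x-c_{x'})^\dagger(c_x-c_{x'})\ge\frac{N_\Lambda-1}{C|\Lambda|}.$$

Take $\Omega_m=\prod_i(1+\lambda^2|x_i-x_i^0|^2)^{-2}$ and $s_m=\sum\Omega_mp$. Since $|h\Omega_m|\le C\lambda^2\Omega_m$, Eq. (B2) gives $\sum\Omega_mD\le C\lambda^2s_m$.

Now tile space by cubes of volume about $1/(\vartheta\lambda^2)$, as in Ref. [16]. The preceding operator bound gives

$$\sum\Omega_mD\ge C^{-1}\vartheta\lambda^2\big(s_m-C\vartheta\lambda^{-1}s_{m-1}\big).$$

For a large constant $\vartheta$, induction yields $s_m\le C\lambda^{-m}$.

*Pointwise bound.* Take

$$\Omega=\varrho^{-(3m-2-\eta)}\,\Omega_m,\qquad\varrho^2=r_0^2+|\mathbf x-\mathbf x^0|^2.$$

The first factor is strictly superharmonic in $3m$ dimensions. Taylor expansion gives

$$h\Omega\ge\Omega\,\big(\eta\varrho^{-2}/C-C\varrho^{-4}-C\lambda^2\big).$$

Choose $r_0$ large. Then $h\Omega-(2m\nu+4\lambda^2)\Omega$ is positive for $\varrho\le1/(C\lambda)$, and bounded below by a positive constant at $\mathbf x^0$. Elsewhere it is at least $-C\lambda^{3m-\eta}\Omega_m$. Equation (B2) therefore gives

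$$p(\mathbf x^0)+Y(\mathbf x^0)\le C\lambda^{3m-\eta}s_m\le C\lambda^{2m-\eta}.$$

Taking $m=m_0$ with all points equal gives the bound on heavy sites. ∎

## Appendix C: Proof of Lemma 3

Integration by parts in Fourier space bounds $e^{-\tau h}\theta_r$ by $Ce_{r'}$, where $r'^2=r^2+\tau$. Each lattice derivative gains a factor $1/r'$. The same holds for the heat kernel $k_\tau=e^{-\tau h}\delta_0$, with $r=1$. We repeatedly use Duhamel's formula together with $\|e^{-\tau\mathsf L}\|\le1$.

*Short scales.* Let $f$ be a dyadic piece of $\delta_0-\theta_R$, supported at momenta between $1/r$ and $4/r$. Then $f_\tau=e^{-\tau h}f$ is bounded by $Ce^{-\tau/Cr^2}e_r$, and (7) gives

$$\|c(f)\Phi\|\le\int_0^\infty d\tau\,\big\|c(f_\tau)(\mathsf L+\nu)\Phi-(J+J')(f_\tau)\Phi\big\|.\tag{C1}$$

For $r\le R_0$, Eq. (8) bounds this by $\lambda^2r^{1/2}$. This proves (9) for $R=R_0$.

*Pairs.* The amplitude $\Phi_2=c_xc_y\Phi$ obeys

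$$(\mathsf L+h_x+h_y+\Sigma)\Phi_2=\mathcal R.$$

The source $\mathcal R$ consists of $c_xc_y(\mathsf L+2\nu)\Phi$ and of terms with at least three annihilators and a creator near $x$ or $y$. Test it against a kernel bounded by $e_r\otimes e_r$. By (6), the result is $\lesssim\lambda^4+\lambda^3r^{-3/2}$. The same test of $\Sigma\Phi_2$ gives $\lesssim\lambda^2r^{-3}$.

Therefore $\Xi=c_x^{R_0}c_y^{R_0}\Phi$ satisfies $\|(\mathsf L+h_x+h_y)\Xi\|\lesssim\lambda^4$. Duhamel's formula up to time $\lambda^{-2}$ gives $\|\nabla\Xi\|\lesssim\lambda^3$.

The difference $F=\Phi_2-\varphi\,\Xi$ vanishes on the diagonal. Using the scattering equation for $\varphi$, we find

$$(\mathsf L+h_x+h_y)F=-\Sigma F+\mathcal R+\mathcal R',\qquad\|\mathcal R'\|\lesssim\lambda^4+\lambda^3(1+|x-y|)^{-2}.$$

Apply Duhamel's formula up to $\tau=R_0^2\nu^{-\eta}$. The end term is $\lesssim\lambda^2\tau^{-1/2}$, because the heat kernel suppresses $\Phi_2-\Xi$ and $1-\varphi\le C/(1+|x-y|)$. The sources give $\lesssim\lambda^4\tau+\lambda^3\tau^{1/4}$. All of these are $\lesssim\lambda^{8/3}$.

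It remains to absorb $\Sigma F$. As $U\to\infty$, only the twelve nearest-neighbor hops onto the diagonal survive in $\Sigma$. Moreover, $\int d\tau\sum_z|k_\tau(x-z)k_\tau(y-z)|$ tends to $G_0(x-y)$, uniformly in $x-y$. For $x\ne y$, the coefficient of $\sup\|F\|$ is thus at most

$$12Z_0\max_{r\ne0}G_0(r)+o(1)=6w-1+o(1)<0.6.$$

Hence $\sup\|F\|\lesssim\lambda^{8/3}$.

Define

$$\mathsf H(R)=\lambda^{2/3}+\lambda^{-1}\sup_{x,\Phi}\|(c_x-c_x^R)\Phi\|.$$

For every $R\ge R_0$, the bounds on $F$ and $\nabla\Xi$, together with (5), prove (10) with $\mathsf H(R)$ in place of $\lambda R^{1/2}$. Equation (6) and the weighted form of (5) then prove (11), with the same replacement.

*Long scales.* We finish with a Littlewood–Paley iteration. For $r\ge R_0$, use this version of (11) in (C1), with smoothing scale $20r$. The factor $(c^{20r})^2$ carries momenta below $0.2/r$. So $c_z^\dagger$ may be replaced by its convolution with $f'=\theta_{r/8}-\theta_{4r}$, a kernel that annihilates $c^{20r}$. By (5),

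$$\|c^\dagger(f')(c^{20r})^2\Phi\|\lesssim\lambda^2r^{-3/2}+\lambda^3\mathsf H(20r).$$

The other terms in (C1) obey the same bound. Thus

$$\|c(f)\Phi\|\lesssim\lambda^2r^{1/2}+\lambda^3r^2\,\mathsf H(20r).$$

Summing over dyadic $r\le R$, and using $\mathsf H(20r)\le C\mathsf H(40R)$, gives

$$\mathsf H(R)\lesssim\lambda R^{1/2}+(\lambda R)^2\,\mathsf H(40R).$$

We have $\mathsf H\lesssim1$ by Lemma 2, while $\lambda R\le\nu^{\beta/4}$ and $\eta\ll\beta$. After $O(1/\beta)$ iterations, $\mathsf H(R)\lesssim\lambda R^{1/2}$. ∎
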